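\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,times,hyperref}
\usepackage[hmargin=1.2in,vmargin=1.2in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{repmain}{Theorem \ref{thm:main}}
\newtheorem*{repcube}{Theorem \ref{thm:cube}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{qu}[thm]{Question}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\hh}{\mathfrak h}
\newcommand{\kk}{\mathfrak k}
\newcommand{\Lk}{\operatorname{Lk}}
\newcommand{\lev}{\operatorname{lev}}

\begin{document}
\title{Morse geodesics and CAT(0) quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We use Morse geodesics to carry out small cancellation without leaving the class of CAT(0) groups. Consider finitely many torsion-free, non-cyclic groups with Morse elements, each acting geometrically on a CAT(0) cube complex, on a geodesically complete piecewise Euclidean CAT(0) $2$--complex, or on a Hadamard manifold with a point of negative curvature. We prove that they have a common quotient which is a CAT(0) group and contains any prescribed torsion-free CAT(0) group. As a corollary, each of them has an infinite CAT(0) quotient with property (T) and no nontrivial finite quotients. In the cubical case, the main step is a new cubulation in which the coarse negative curvature of a Morse geodesic becomes visible in the link of a single vertex.
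\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and Overview}

A geodesic in a CAT(0) space can resemble a geodesic of hyperbolic space in several ways. It can be Morse, it can be contracting, or it can give rise to cutpoints in asymptotic cones. Sultan \cite{sultan} proved that these properties are equivalent. The rank rigidity theorems of Caprace--Sageev \cite{cs} and Cavallucci--Lytchak--Stadler \cite{cls} show that such geodesics are the rule: among cube complexes and geodesically complete spaces with a geometric action, the exceptions are essentially products, symmetric spaces and buildings.

For a group, a principal benefit of hyperbolic behavior is a large supply of quotients. Any two non-elementary hyperbolic groups have a common non-elementary hyperbolic quotient, and every countable group embeds in a quotient of each of them \cite{olsh93,olsh95,delzant}. The theory has been extended to relatively hyperbolic groups \cite{amo} and acylindrically hyperbolic groups \cite{dgo,hull}, so it applies to CAT(0) groups with Morse elements. However, its methods are coarse, and they put no CAT(0) metric on the quotient. Even hyperbolicity of the quotient would not supply one, in view of the example in \cite{openai}.

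In this paper we keep the curvature bound. The following is our main result.

\begin{repmain}[Main Theorem]
Let $G_1,\dots,G_m$ be torsion-free, non-cyclic groups, each containing a Morse element. Suppose that each acts geometrically on a CAT(0) space of one of the following kinds:
\begin{enumerate}
\item a cube complex;
\item a geodesically complete piecewise Euclidean complex which has dimension two, or has a point whose link has diameter greater than $\pi$;
\item a Riemannian manifold whose sectional curvatures are all negative at some point.
\end{enumerate}
Let $A$ be any torsion-free CAT(0) group. Then there are a torsion-free, non-cyclic CAT(0) group $Q$, containing $A$ and containing a Morse element, and epimorphisms $G_i\to Q$ for all $i$. These can be chosen injective on prescribed finite subsets.
\end{repmain}

No hyperbolicity, relative hyperbolicity or residual finiteness is assumed. The proof rests on a local strengthening of the Morse property. We say that a geodesic has a \emph{hinge} at a point if its two directions there are at distance strictly greater than $\pi$ in the link. The excess over $\pi$ leaves room for a corner of a relator disc. A cube complex with Morse geodesics need not contain any hinge, since all of its links may be joins. Our second theorem creates one.

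\begin{repcube}
Let $G$ be a torsion-free, non-cyclic group with a Morse element which acts geometrically on a CAT(0) cube complex. Then $G$ acts geometrically on a CAT(0) cube complex in which some axis has a hinge.
\end{repcube}

Theorem \ref{thm:main} has several predecessors. The idea of folding relator discs together along their common pieces comes from Gromov \cite{gromov} and Brown \cite{brown}, who used it for uniform small cancellation quotients of free groups. Section \ref{sec:quot} adapts this idea, with a different folding region. Fujiwara and Manning \cite{fm} constructed CAT(0) fillings of cusped hyperbolic manifolds. Wise's cubical small cancellation theory \cite{wise} gives cubulated quotients in many cases, notably for hyperbolic groups \cite{fw}; see also \cite{ms} for free products. An infinite cubulated group never has property (T), so those methods cannot give Corollary \ref{cor:T} below. Cubulations of hyperbolic groups are deformed by a different method in \cite{fh}. We do not treat groups with torsion, or groups $G_i$ acting on arbitrary CAT(0) spaces.

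The paper is organized as follows. Section \ref{sec:back} collects definitions and known results. Section \ref{sec:proofs} constructs hinges and then uses them to construct quotients. Section \ref{sec:app} gives applications, and Section \ref{sec:qu} records what remains open.

\section{Background}\label{sec:back}

An action is \emph{geometric} if it is isometric, proper and cocompact. Actions on complexes are cellular, and Riemannian manifolds have dimension at least two. The torsion-free CAT(0) groups are exactly the fundamental groups of compact, locally CAT(0) geodesic spaces.

\begin{defn}[Morse]
A quasi-geodesic $\gamma$ is \emph{Morse} if every quasi-geodesic with endpoints on $\gamma$ stays within a distance of $\gamma$ depending only on its constants. An element of a finitely generated group is \emph{Morse} if its powers form a Morse quasi-geodesic.
\end{defn}

For a geometric action on a CAT(0) space, an element of infinite order is Morse if and only if its axis is strongly contracting \cite{sultan}, if and only if its axis bounds no flat half-plane \cite{bf}. We write $a^\pm$ for the endpoints of the axis of $a$. The next lemma is standard; see \cite[III.3]{ballmann} and \cite{bbuyalo,ham,dgo}.

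\begin{lem}\label{lem:rankone}
Let a torsion-free, non-cyclic group $G$ act geometrically on a CAT(0) space $X$, and let $a\in G$ be Morse.
\begin{enumerate}
\item[R1:] The group $E(a)=\{h: ha^ih^{-1}=a^j\text{ for some }i,j\ne0\}$ is infinite cyclic.
\item[R2:] As $k\to\infty$, the maps $a^{\pm k}$ converge to $a^\pm$ uniformly on compact subsets of $(X\cup\partial X)\setminus\{a^\mp\}$.
\item[R3:] There is $h\in G$ with $\{ha^-,ha^+\}\cap\{a^-,a^+\}=\emptyset$.
\item[R4:] For all $\xi,\eta\in\partial X$ there are $g_k\in G$ with $g_kx\to\xi$ and $g_k^{-1}x\to\eta$ for all $x\in X$.
\end{enumerate}
\end{lem}

\subsection{CAT(0) geometry}
A point $p$ is \emph{conical} if it has a neighborhood isometric to a neighborhood of the apex in the Euclidean cone over a compact space $\Lk(p)$. Every point of a locally finite piecewise Euclidean complex is conical. We give $\Lk(p)$ its length metric $d_p$, which may exceed $\pi$ or be infinite. In a proper CAT(0) space, the direction at $p$ of the geodesic to $z$ depends continuously on $z\in(X\cup\partial X)\setminus\{p\}$. We use the following facts from \cite[Chapters II.3, II.4, II.11]{bh}.
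\begin{enumerate}
\item[C1:] A Euclidean cone is CAT(0) if and only if its link is CAT(1).
\item[C2:] A compact, locally CAT(1) length space is CAT(1) unless it contains an isometrically embedded circle of length less than $2\pi$.
\item[C3:] Gluing two CAT(0) spaces along complete convex subsets gives a CAT(0) space in which both are convex.
\item[C4:] A locally isometric embedding between compact, locally CAT(0) geodesic spaces is $\pi_1$--injective.
\end{enumerate}

\begin{defn}[hinge]
A local geodesic has a \emph{hinge} at a conical point $p$ if its backward and forward directions $u,v$ at $p$ satisfy $d_p(u,v)>\pi$.

A non-cyclic group is \emph{hinged} if it is the fundamental group of a compact, locally CAT(0) space $M$ containing a closed geodesic with a hinge. Here we require $M$ to be either a finite piecewise Euclidean complex, or a manifold which is Riemannian away from one conical point whose link is a round sphere.
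\end{defn}

A flat half-plane along a geodesic gives a path of length $\pi$ between its two directions at each point. Thus a closed geodesic with a hinge represents a Morse element.

\subsection{Cube complexes}
A \emph{halfspace} $\hh$ of a CAT(0) cube complex is a component of the complement of a hyperplane $\partial\hh$. The other component is denoted $\hh^*$. Two disjoint hyperplanes are \emph{strongly separated} if no hyperplane meets both. In that case, the points lying within a given distance of both form a bounded set \cite{bc}. Finitely many pairwise intersecting convex subcomplexes have a common vertex.

\begin{thm}[{\cite[Sections 5 and 6]{cs}}]\label{thm:cs}
Let an infinite group $G$ act geometrically on a CAT(0) cube complex. After passing to the essential core, either the complex is a product of two unbounded complexes, or there are a Morse element $a$ and a halfspace $\hh$ such that $a\hh\subset\hh$ and $\partial\hh$, $a\partial\hh$ are strongly separated.
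\end{thm}

\section{Proof of Theorems}\label{sec:proofs}

\subsection{Hinges in geodesically complete spaces}
We begin with the two easier sources of hinges.

\begin{lem}\label{lem:complete}
Let a torsion-free, non-cyclic group $G$ with a Morse element act geometrically on a geodesically complete CAT(0) space. If some conical point $p$ has a link of diameter greater than $\pi$, then some axis has a hinge at $p$.
\end{lem}

\begin{proof}
Choose $u,v$ with $d_p(u,v)>\pi$ and extend them to rays. By R4 there is $g\in G$ such that the directions from $p$ to $g^{-1}p$ and $gp$ are close enough to $u$ and $v$ to be more than $\pi$ apart. The union of the segments $[g^kp,g^{k+1}p]$ is the required axis.
\end{proof}

\begin{lem}\label{lem:manifold}
Let $M$ be a closed, nonpositively curved manifold whose sectional curvatures at $p$ are negative. Its metric can be changed near $p$ so that it stays locally CAT(0), is Riemannian away from $p$, and has a conical point at $p$ whose link is a round sphere of radius greater than one.
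\end{lem}

\begin{proof}
In polar coordinates the metric is $dr^2+r^2k_r$, where $k_r$ is smooth up to $r=0$, the metric $k_0$ is round, and $\partial_rk_r=0$ at $r=0$.

First replace it by $dr^2+\lambda^2r^2k_r$ with $\lambda>1$. This does not change the shape operators of the distance spheres. By the Riccati, Codazzi and Gauss equations, the curvature tensor $\mathrm{Rm}$ becomes $\lambda^2\mathrm{Rm}-(\lambda^4-\lambda^2)\,\mathrm{II}\wedge\mathrm{II}$. Small spheres are convex, so the curvature is still negative on a small punctured ball. For $\lambda$ close to $1$ we can return to the old metric across a fixed annulus, keeping the curvature negative.

It remains to make the metric exactly conical. For small $\rho$, replace it near $p$ by
\[
dr^2+f(r)^2k_{\rho\chi(r/\rho)},\qquad f(r)=\lambda r+\rho^3\psi(r/\rho).
\]
Here $\chi\ge0$ is smooth, with $\chi(s)=0$ for $s\le1$ and $\chi(s)=s$ for $s\ge2$. The function $\psi$ is smooth with compact support in $(0,\infty)$. It satisfies $\psi''\ge0$ on $[0,1]$, $\psi''\ge C$ on $[1,2]$, and $\psi''\ge-\eta$ everywhere.

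For $r\le\rho$ this is a warped product with $f''\ge0$ and $f'>1$, so it is nonpositively curved. Consider the rest of the modified region, and let $\rho\to0$. Write $s=r/\rho$, and write the shape operator as $f'/f+B$. Then $B=O(\rho)$, and the radial curvature operator is
\[
-\frac{\psi''(s)}{\lambda s}-\Big(\frac2rB+B'+B^2\Big)+o(1).
\]
For $1\le s\le2$ the bracket is bounded independently of $\psi$ and $\rho$. For $s\ge2$ it is the corresponding term for the old metric, and so is uniformly positive definite. Hence the radial curvatures are uniformly negative if $C$ is large and $\eta$ is small. The Codazzi terms are $O(1)$, while the tangential curvatures are $(1-f'^2)/f^2+O(1)$ and tend to $-\infty$. So all sectional curvatures in this region are negative for small $\rho$. Near $r=0$ the metric is the cone over a sphere of radius $\lambda$, which is CAT(0) by C1.
\end{proof}

\subsection{Hinges in cube complexes}

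\begin{thm}\label{thm:cube}
Let $G$ be a torsion-free, non-cyclic group with a Morse element which acts geometrically on a CAT(0) cube complex $X$. Then $G$ acts geometrically on a CAT(0) cube complex $X'$ in which some axis has a hinge.
\end{thm}

The idea is to choose a periodic path which has only short overlaps with its translates, and then to prescribe a schedule by which it crosses each hyperplane gradually. One hyperplane in each period is crossed much more slowly than the others. The hinge appears at the moment when one slow crossing ends and the next begins.

We first construct the path. Take $a$ and $\hh$ from Theorem \ref{thm:cs}, and fix a vertex $o\in\hh\setminus a\hh$. By R2, the halfspaces $a^k\hh$ shrink to $a^+$ and the halfspaces $a^{-k}\hh^*$ shrink to $a^-$. Let $h$ be as in R3. For $k$ large, the element $b=a^kha^k$ satisfies
\[
b\hh\subset a\hh,\qquad ba^+,\ b^{-1}a^-\notin\{a^-,a^+\}.
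\]
In particular $b$ does not lie in $E=E(a)$, so $E\cap bEb^{-1}=1$.

For integers $\kappa$ and $r$ to be chosen, put
\[
g=a^{m_1}b\,a^{m_2}b\cdots a^{m_r}b,\qquad m_l=\kappa(r+l).
\]
This word has $n\ge\kappa r^2$ letters. Repeat it periodically, and let $g_i$, $i\in\Z$, be its prefixes, so that $g_0=1$ and $g_{i+n}=gg_i$. Extend $m_l$ periodically, and let $x_l$ be the prefix at which the $l$-th run of the letter $a$ begins. Let $\gamma$ be the piecewise geodesic path through the points $g_io$.

The halfspaces $\hh_i=g_i\hh$ are nested, and their boundaries are pairwise strongly separated. Define the \emph{level} $\lev W$ of a hyperplane $W$ to be the least $i$ with $W\cap\hh_i=\emptyset$. Since $W$ meets at most one of the hyperplanes $\partial\hh_j$, we have
\[
W\subset\hh_{i-2}\setminus\hh_i,\qquad i=\lev W.
\]
Thus each end of $\gamma$ eventually lies on one side of $W$. We say that $\gamma$ \emph{crosses} $W$ if these sides differ. This happens exactly when $W$ separates $g_{i-3}o$ from $g_io$. So $\gamma$ crosses at least one and at most $K$ hyperplanes of each level, where $K$ is independent of $\kappa$ and $r$.

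The next lemma is a cubical form of the usual small cancellation property of such words; compare \cite{olsh93,hull}.

\begin{lem}\label{lem:private}
There is $\kappa$ such that the following holds for all large $r$, with $D=10\kappa r$. If $h\in G$ and $h\gamma$ crosses two hyperplanes whose levels differ by at least $D$, then $h\in\langle g\rangle$.
\end{lem}

\begin{proof}
All constants in this proof are independent of $\kappa$ and $r$. Let $\mathcal C=E\cdot\partial\hh$. This set consists of $\mu\ge1$ orbits of $\langle a\rangle$, and each orbit is a strongly separated chain running from $a^-$ to $a^+$.

We claim that there is a constant $c_0$ with the following property for large $r$: if $\gamma$ crosses at least $c_0$ hyperplanes of $x\mathcal C$, then $xE=x_lE$ for some $l$. Indeed, for some $y\in xE$ the path crosses $W_k=ya^k\partial\hh$ for $\lfloor c_0/\mu\rfloor$ consecutive values of $k$. Put $i_k=\lev W_k$. The point $g_{i_k}o$ is at bounded distance from $W_k$. Since $W_k$ and $W_{k+1}$ are at bounded distance, $|i_k-i_{k+1}|$ is bounded. Hence $g_{i_k}o$ is close to both $W_k$ and $W_{k+1}$. By strong separation it is at bounded distance from $ya^ko$.

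For large $r$, the indices $i_k$ lie in at most two runs. So there is $l$ such that $g_{i_k}=x_la^{j_k}$ for at least half of our values of $k$. The corresponding elements $a^{-k}y^{-1}x_la^{j_k}$ lie in a fixed finite set. If $c_0$ is large then two of them coincide, which gives $y^{-1}x_l\in E$. This proves the claim.

All but finitely many hyperplanes of $\mathcal C$ lie in any given neighborhood of $\{a^-,a^+\}$. Moreover, each hyperplane meets $ba^c\hh$ and $b^{-1}a^{-c}\hh^*$ for only finitely many $c\ge0$. We can therefore fix $c$ such that
\[
U^+=ba^c\hh\quad\text{and}\quad U^-=b^{-1}a^{-c}\hh^*
\]
miss both $Eo$ and all hyperplanes of $\mathcal C$. For $m\ge0$, the number of hyperplanes of $\mathcal C$ separating $U^-$ from $a^mU^+$ then differs from $\mu m$ by at most a constant $c_1$. Choose $\kappa>2c_1$. For large $r$, the halfspaces $x_lU^-$ and $x_la^{m_l}U^+$ have the forms $\hh_j^*$ and $\hh_{j'}$, with $j,j'$ within $c+1$ of the ends of the $l$-th run. Thus $\gamma$ crosses $\mu m_l$ hyperplanes of $x_l\mathcal C$, up to an error of $c_1$.

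Now let $h$ be as in the statement. One end of $h\gamma$ lies outside some $\hh_i$, and the other lies in $\hh_{i+D-2}$. Between these indices there are two consecutive runs, say $l$ and $l+1$, with margins larger than $c+1$. So the same counts hold for $h\gamma$ and the sets $x_l\mathcal C$ and $x_{l+1}\mathcal C$. By the claim and the choice of $\kappa$,
\[
h^{-1}x_lE=x_{l'}E,\qquad h^{-1}x_{l+1}E=x_{l''}E,\qquad l'\equiv l,\quad l''\equiv l+1\pmod r.
\]
The sets $x_{l'}Eo$ and $x_{l''}Eo$ are therefore within $d(o,bo)$ of each other. If $l''\ne l'+1$, then an entire run lies between the runs $l'$ and $l''$. Since $Eo$ misses $U^\pm$, the two sets are then separated by at least $\kappa r-2c-2$ hyperplanes, which is impossible for large $r$. Hence $l''=l'+1$. Writing $l'=l+kr$, we see that $hg^k$ fixes both cosets $x_lE$ and $x_{l+1}E$. It thus lies in a conjugate of $E\cap bEb^{-1}=1$.
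\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cube}]
Put $L=K(D+1)$. Since $n$ grows quadratically in $r$ while $D$ and $L$ grow linearly, we may assume $n\ge10(L+D)$.

\medskip\noindent\textbf{Step 1: The schedule.}
Call the hyperplanes $S_j=g^j\partial\hh_{-\lfloor n/2\rfloor}$ \emph{slow}. Enumerate the other hyperplanes crossed by $\gamma$ as $O_k$, $k\in\Z$, in order of level. Do this so that $\lev O_0=0$ and $gO_k=O_{k+T}$ for some $T>0$. Then
\[
\lev O_{k+L}\ge\lev O_k+D\ \text{ for all }k,\qquad |\lev O_k|\le L\ \text{ for }|k|\le L.
\]
A \emph{track} is either the sequence $(S_j)$, or one of the $L$ sequences $(O_{k+jL})_{j\in\Z}$. Distinct hyperplanes in a track have levels at least $D$ apart.

We consider functions $y$ from the halfspaces of $X$ to $[0,1]$ with $y(\kk)+y(\kk^*)=1$. The group $G$ acts on these functions. If $\gamma$ crosses $W$, we write $y(W)$ for the value on the side containing the forward end of $\gamma$. Put $[s]=\min\{1,\max\{0,s\}\}$, and for $t\in\R$ define $y_t$ by
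\[
y_t(O_k)=\Big[\frac{t-k}{L}\Big],\qquad y_t(S_j)=\Big[\frac tT-j+1\Big],
\]
together with $y_t(\kk)=1$ whenever $\kk$ contains both ends of $\gamma$. Then $gy_t=y_{t+T}$. In each track, one coordinate starts to move exactly when the preceding one stops.

\medskip\noindent\textbf{Step 2: The new complex.}
Put $N=LT$. For $t\in\Z$, let $B_t$ be the finite set of functions with values in $\frac1N\Z$ which lie between $y_t$ and $y_{t+1}$ in each coordinate. Regard a vertex of $X$ as the indicator function of the halfspaces containing it, and interpolate linearly along edges. Let $\Omega$ consist of all $G$--translates of the sets $B_t$, together with the points of the $1$--skeleton of $X$ having values in $\frac1N\Z$. Any two elements of $\Omega$ differ in finitely many coordinates, and $\Omega$ has finitely many $G$--orbits.

The inequalities $z(\kk)\ge j/N$, for $1\le j\le N$, define walls in $\Omega$. The points of the $1$--skeleton show that different hyperplanes, and different thresholds on one side of a hyperplane, give different walls. Let $X'$ be the dual CAT(0) cube complex \cite{sageev,cn}, with edges of length $1/N$. Its vertices are the functions $y$ with values in $\frac1N\Z$ which differ from elements of $\Omega$ in finitely many coordinates and satisfy
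\begin{equation}\label{eq:vertex}
\text{for all $\kk,\kk'$ there is $z\in\Omega$ with $z(\kk)\ge y(\kk)$ and $z(\kk')\ge y(\kk')$.}
\end{equation}
An edge changes the coordinate of one hyperplane by $1/N$. A cube is present whenever its $1$--skeleton is.

We check that the action on $X'$ is geometric. There is $R$ such that each $z\in\Omega$ agrees with some vertex $x(z)$ of $X$ on all hyperplanes farther than $R$ from $x(z)$. Let $\mathcal N(\kk)$ be a cubical neighborhood of $\kk$, of uniformly bounded radius, which is convex and contains the $R$--neighborhood of $\kk$. If $z(\kk)>0$ then $x(z)\in\mathcal N(\kk)$.

Let $y$ be a vertex of $X'$. By \eqref{eq:vertex}, the subcomplexes $\mathcal N(\kk)$ with $y(\kk)>0$ intersect pairwise. All but finitely many of them contain $o$. Take the vertex $x$ combinatorially nearest to $o$ in the intersection of those finitely many. Each remaining subcomplex contains $o$ and meets that intersection, so by convexity it contains $x$. It follows that $y$ agrees with $x$ on all hyperplanes outside a uniformly bounded distance from $x$. Thus each $x$ arises from boundedly many $y$, and adjacent or equal vertices $y$ give vertices $x$ at bounded distance. Hence $X'$ is locally finite and $G$ acts geometrically on it.

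We will use the following consequence of Lemma \ref{lem:private}.
\begin{enumerate}
\item[($*$)] Suppose $\lev W'\ge\lev W+D$. Let $\kk$ be the side of $W$ containing $W'$, and let $\kk'$ be the side of $W'$ not containing $W$. If a vertex $y$ of $X'$ has $y(\kk)<1$ and $y(\kk')>0$, then there are $t\in\Z$ and $z\in B_t$ with $z(\kk)\le y(\kk)$ and $z(\kk')\ge y(\kk')$. Moreover, $\gamma$ crosses $W$ and $W'$, and its forward end lies in $\kk'$.
\end{enumerate}
Indeed, \eqref{eq:vertex} gives $z\in\Omega$ satisfying the two inequalities. Since $\kk'\subset\kk$, this $z$ is not in the $1$--skeleton of $X$. So $z\in hB_t$ for some $h$ and $t$. Then $h\gamma$ has one end in $\kk^*$ and one in $\kk'$, and Lemma \ref{lem:private} gives $h\in\langle g\rangle$.

\medskip\noindent\textbf{Step 3: The path $t\mapsto y_t$ is an axis of $g$.}
Each $B_t$ spans a Euclidean box in $X'$, and our path runs along the diagonals of these boxes. Suppose $W$ precedes $W'$ in a track. No point of any $B_t$ has $z(W)<1$ and $z(W')>0$. By ($*$),
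\begin{equation}\label{eq:track}
\text{no vertex $y$ of $X'$ has $y(W)<1$ and $y(W')>0$.}
\end{equation}
Consequently at most one coordinate from each track varies on any cube of $X'$. Define $F:X'\to\R^{L+1}$ by summing $y(W)-y_0(W)$ over each track. This map is $1$--Lipschitz on each cube, and hence on $X'$. It takes our path, with the same speed, to the straight line $t(1/L,\dots,1/L,1/T)$. The path is therefore a geodesic.

\medskip\noindent\textbf{Step 4: The link of $q=y_0$.}
Consider the following edges at $q$, viewed as vertices of $\Lk(q)$. Let $e$ be the edge lowering the coordinate $S_0$, and let $I$ be the simplex spanned by the edges lowering $O_{-L},\dots,O_{-1}$. Let $e'$ be the edge raising $S_1$, and let $J$ be the simplex spanned by the edges raising $O_{-L+1},\dots,O_0$. The backward direction $u$ of the axis is interior to the simplex $e*I$. The forward direction $v$ is interior to the disjoint simplex $e'*J$.

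We claim that every neighbor $f$ of $e$ lies in $I$. Let $W\ne S_0$ be the hyperplane whose coordinate is changed by $f$. Let $y$ be the corner opposite $q$ in the square spanned by $e$ and $f$, so that $y(S_0)<1$.

\emph{Case 1: $\lev W\ge\lev S_0+D$.} Let $\kk'$ be the side of $W$ not containing $S_0$. Suppose $f$ raises the coordinate $\kk'$. Then ($*$) gives $z\in B_t$ with $z(S_0)<1$ and $z(\kk')>q(\kk')$. The first inequality forces $t\le-1$, which contradicts the second.

So $f$ lowers $\kk'$, and $q(\kk')>0$. The backward end of $\gamma$ is not in $\kk'$, so $W$ is a hyperplane whose crossing starts before time $0$. In view of its level, $W=O_k$ with $k\le-1$. If $k<-L$, then $y(O_k)<1$ and $y(O_{k+L})>0$, contrary to \eqref{eq:track}. Hence $f\in I$.

\emph{Case 2: $\lev W<\lev S_0+D$.} Then $\lev W<-L-D$. Let $\kk$ be the side of $W$ containing $O_{-1}$. Either $\kk$ contains both ends of $\gamma$, or $W=S_j$ with $j<0$, or $W=O_k$ with $k<-L$. In each case $y_t(\kk)=1$ for all $t\ge-1$. So $f$ lowers $\kk$. Since $y(O_{-1})>0$, statement ($*$) gives $z\in B_t$ with $z(\kk)<1$ and $z(O_{-1})>0$. The second inequality forces $t\ge-1$, which contradicts the first.

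This proves the claim. Reversing time, with $O_{-L+1}$ in place of $O_{-1}$, shows that every neighbor of $e'$ lies in $J$.

\medskip\noindent\textbf{Step 5: The hinge.}
Consider a shortest path from $u$ to $v$ in $\Lk(q)$; if there is none we are done. By Step 4 it passes through a point $w\in I$, and later through a point $w'\in J$. Let $\bar F:X'\to\R^L$ be $F$ with the slow track omitted. It is $1$--Lipschitz and homogeneous about $q$. It identifies $I$ and $J$ isometrically with the unit vectors of the negative and positive orthants. Hence $d_q(w,w')\ge\angle(\bar Fw,\bar Fw')$.

Put $\nu=(1,\dots,1)/\sqrt L$ and $\tau=(1+L/T^2)^{-1/2}<1$. Then
\[
\cos d_q(u,w)=\tau\langle-\nu,\bar Fw\rangle,\qquad \cos d_q(w',v)=\tau\langle\nu,\bar Fw'\rangle,
\]
and both inner products are strictly positive. Therefore
\[
d_q(u,v)>\angle(-\nu,\bar Fw)+\angle(\bar Fw,\bar Fw')+\angle(\bar Fw',\nu)\ge\pi.\qedhere
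\]
\end{proof}

\subsection{From hinges to quotients}\label{sec:quot}

\begin{thm}\label{thm:quot}
The conclusion of Theorem \ref{thm:main} holds for any hinged groups $G_1,\dots,G_m$ and any torsion-free CAT(0) group $A$.
\end{thm}

\begin{proof}
Write $G_i=\pi_1M_i$, where $M_i$ contains a closed geodesic $\alpha_i$ with a hinge at $p_i$. Replacing $A$ by $A*F_2$, we may assume that $A$ is not cyclic. Write $A=\pi_1M_A$ with $M_A$ compact and locally CAT(0).

\medskip\noindent\textbf{Step 1: The relators.}
Choose neighborhoods of the two directions of $\alpha_i$ at its hinge which are more than $\pi$ apart. Let $\beta_i$ be the geodesic loop at $p_i$ representing $\alpha_i^kh\alpha_i^k$, where $h$ is given by R3. By R2, its initial and terminal directions lie in the respective neighborhoods when $k$ is large. Thus every positive word in $\alpha_i,\beta_i$ is a local geodesic with a hinge at each junction. The elements $\alpha_i$ and $\beta_i$ do not commute.

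Represent finitely many nontrivial generators of $A$ by geodesic loops $s_j$ at a base point of $M_A$. Let $M_0$ be the wedge of the spaces $(M_i,p_i)$ and of two circles $t_j,t_j'$ for each $j$. Call the wedge point $p$. Form $M$ by joining $p$ to the base point of $M_A$ with an edge $e$, the \emph{bridge}.

Let $Z_1$ consist of the circles $t_j$ and $t_j'$, the loops $t_je\,s_je^{-1}t_j'$, and geodesic loops at $p$ representing finite generating sets of $G_2,\dots,G_m$. For $i>1$, let $Z_i$ consist of geodesic loops at $p$ representing a finite generating set of $G_1$. For each $i$ and each $z\in Z_i$, take a \emph{relator}
\[
z\,\beta_i\alpha_i^{k_1}\beta_i\alpha_i^{k_2}\cdots\beta_i\alpha_i^{k_n}\beta_i.
\]
Here $n$ is large. The exponents lie between $n$ and a fixed multiple of $n$, and no exponent is used twice in the whole family. Each relator is a closed local geodesic in $M$. Each $G_i$ maps onto any quotient of $\pi_1M$ in which the relators are trivial.

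A \emph{corner} is a passage of a relator through $p$ at which it has a hinge. A \emph{side} is a subpath between consecutive corners. Every relator has at least $n^2$ corners, and all sides belong to a finite list independent of $n$.

An \emph{overlap} is a maximal isometry, other than the identity, between nondegenerate parameter intervals of relators which trace the same path in $M_0$. It may reverse orientation, and the two relators may be equal. At each end of an overlap the two relators continue in different directions. Indeed, geodesics in $M_0$ with the same initial direction share an initial segment. The relators cannot both enter the bridge, since different passages along the bridge are adjacent to different circles.

Overlaps have length at most $\Lambda=O(n)$, by the usual argument in a free group. To recall it, cut all our loops at their visits to $p$, and regard the relators as reduced words in the resulting letters. Since $\alpha_i$ and $\beta_i$ do not commute, each interior block $\alpha_i^k$ extends to a maximal $\alpha_i$--periodic subword of length $k|\alpha_i|+c_i$, with $c_i$ independent of $k$. All long periodic subwords of this kind come from blocks. An overlap longer than a suitable multiple of $n$ must match two of these interior subwords in their entirety. They then have the same exponent, so they are the same subword. A reduced word is not its own inverse, so the overlap would be the identity.

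Call the corners and the endpoints of overlaps \emph{marks}. In the polyhedral parts of $M_0$, the sides consist of finitely many straight segments. In the Riemannian parts, overlaps end only at $p$. Hence there are constants $\ell,\ell'>0$ and $0<\theta\le\pi/4$, independent of $n$, such that:
\begin{itemize}
\item distinct marks on a relator are at least $\ell$ apart, and sides have length at most $\ell'$;
\item distinct directions of relators at $p$, or at any point of a polyhedral part of $M_0$, are at least $\theta$ apart in the link;
\item the two directions at a corner are at least $\pi+\theta$ apart.
\end{itemize}
Put
\[
\varphi=\frac\theta8,\qquad \delta=\frac{8\pi\ell'}{\ell n^2}.
\]
Since $\delta\Lambda\to0$, we may take $n$ so large that $\delta$ and $\delta\Lambda/\ell$ are less than $\varphi/100$.

\medskip\noindent\textbf{Step 2: The discs.}
We build a disc for each relator. On each side erect an isosceles Euclidean trapezoid with base angles $(\pi-\delta)/2$ and height $\ell/(4\delta)$. Its top has length between $\ell/2$ and $\ell'$. Glue consecutive trapezoids along their legs to form a flat annulus, the \emph{collar}. On each top erect an isosceles triangle with legs of length $\ell'/(2\sin(\delta/2))$, and glue these triangles around a common apex.

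The triangles have base angles at least $(\pi-\delta)/2$. So the total angle at each inner vertex of the collar is at least $2\pi$. Each apex angle is at least $\ell\delta/(4\ell')=2\pi/n^2$, so the same holds at the apex. The boundary of the disc has interior angle $\pi-\delta$ at the corners and is straight elsewhere.

\medskip\noindent\textbf{Step 3: Folding.}
Let $I$ be a boundary interval between two marks, of length at most $\Lambda$. The collar near $I$ develops into the plane. There $I$ becomes a convex arc with total turning at most $\delta\Lambda/\ell$. From each endpoint of $I$, draw the segment into the collar making angle $\varphi$ with $I$. The two segments meet, and together with $I$ they bound a thin convex polygon $P(I)$, the \emph{lens} of $I$. Its angle at the meeting point lies in $[\pi-2\varphi,\pi)$.

Segments drawn in the forward sense from two distinct marks $s<s'\le s+\Lambda$ do not meet within distance $\Lambda$. Indeed, $s'$ is at distance at least $(s'-s)\sin(\varphi/2)$ from the first line, whereas the two directions differ by at most $\delta(s'-s)/\ell$. The same holds in the backward sense. It follows that
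\begin{equation}\label{eq:lens}
P(I)\cap P(I')=P(I\cap I'),
\end{equation}
where the lens of a point or of the empty set is that set itself.

An overlap preserves interior corners, so it extends to an isometry of lenses. Attach the discs to $M$ along the relators, and identify the two lenses of every overlap. Call the resulting compact length space $\overline M$.

For interior points of discs, these identifications together with equality already form an equivalence relation. To see this, compose two overlaps whose intervals on the middle disc are $I$ and $I'$. By \eqref{eq:lens} the composite is defined on $P(I\cap I')$. Consider an endpoint of $I\cap I'$. If it is an endpoint of only one of $I,I'$, then the two outer relators separate there. If it is an endpoint of both, then it is already a mark on both outer relators. In either case it corresponds to marks on the outer discs. By \eqref{eq:lens} again, the composite is a restriction of the identity or of the lens isometry of an overlap. The same argument shows:
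\begin{enumerate}
\item[($**$)] Among the three overlaps relating three identified points, the innermost endpoint on either side is shared by at least two.
\end{enumerate}
Finally, no overlap fixes an interior point of a disc. Otherwise it would preserve the set of boundary points nearest to that point. This is impossible for a shift, and for a reflection it would force the relator to backtrack.

\medskip\noindent\textbf{Step 4: Links at points outside $M$.}
Only points with several preimages $z_1,\dots,z_k$ need attention. These lie in the flat collars. Extend the lens isometries to identify a small disc about each $z_i$ with one about $z_1$. At most one forward and one backward segment from a mark pass through $z_1$. Let $H$ and $H'$ be the half-planes on their lens sides. If either is absent, add an auxiliary half-plane, so that in all cases $H\cap H'$ has angle $\pi-\omega$ with $0<\omega\le2\varphi$. By ($**$), any two of the small discs are glued along $H\cap H'$, along $H$, along $H'$, or entirely.

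The link is therefore a graph of the following form. There is one bottom arc of length $\pi-\omega$. At each of its ends are attached some short arcs of length $\omega$. Finally there are top arcs of length $\pi-\omega$, each joining the tip of a left short arc to the tip of a right short arc. Distinct top arcs have distinct pairs of endpoints.

Every embedded cycle contains a top arc. A cycle with one has length $2\pi$. A cycle with two also contains at least two short arcs, so it has length at least $2\pi$. A cycle with three or more has length at least $3(\pi-\omega)>2\pi$. Thus the link is CAT(1).

\medskip\noindent\textbf{Step 5: Points of $M$.}
Suppose first that $x\ne p$ lies in $M_A$, in the bridge, or in a Riemannian $M_i$. A neighborhood of $x$ in $\overline M$ is obtained from a neighborhood in $M$ by attaching finitely many flat half-discs along geodesic segments. It is CAT(0) by C3, and $M$ is locally convex at $x$.

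Every other point $x\in M$ is conical in $\overline M$. Two passages of relators through $x$ with the same pair of directions in $M_0$ are identified near $x$. Two passages which share just one direction in $M_0$ are identified along a sector of angle $\varphi$. So $\Lk(x,\overline M)$ is obtained from $\Lk(x,M)$ as follows.
\begin{itemize}
\item At each direction $u$ in $M_0$ used by a relator, attach a \emph{whisker} $[u,u^*]$ of length $\varphi$. For the direction of the bridge, put $u^*=u$.
\item For each unordered pair $\{u,v\}$ used by a passage, attach one \emph{arc} from $u^*$ to $v^*$. Together with its whiskers, it has length $\pi-\delta$ if the passage is a corner, and $\pi$ otherwise.
\end{itemize}
Each arc has length at least $\pi-3\varphi$. No two arcs have the same endpoints, since each pair involving the bridge is used only once.

This link is locally CAT(1). Consider an isometrically embedded circle in it.
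\begin{itemize}
\item If it contains no arc, it lies in $\Lk(x,M)$ and has length at least $2\pi$.
\item If it contains one arc, it also contains the whiskers of that arc and a path from $u$ to $v$ in $\Lk(x,M)$. Its length is at least $(\pi-\delta)+(\pi+\theta)$ at a corner, and at least $\pi+\pi$ otherwise.
\item If it contains two arcs, then one of the two complementary paths joins distinct tips. Its length is at least $2(\pi-3\varphi)+\theta>2\pi$.
\item If it contains three or more arcs, its length is at least $3(\pi-3\varphi)>2\pi$.
\end{itemize}
By C1 and C2, the space $\overline M$ is locally CAT(0).

\medskip\noindent\textbf{Step 6: The group.}
The group $Q=\pi_1\overline M$ is torsion-free and CAT(0). Two identified points of the discs can be moved together to $M$ within their lenses, so $\pi_1M\to Q$ is onto. The relators are trivial in $Q$, and hence each $G_i\to Q$ is onto. By Step 5, $M_A$ is locally convex in $\overline M$. So $A$ embeds in $Q$ by C4, and $Q$ is not cyclic.

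By the description of the links, a local geodesic of $M$ remains one in $\overline M$ away from $p$. At $p$ its angles are at least $\pi-\delta$. Let $c$ be a nontrivial geodesic loop at $p$ in some $M_i$, with $k$ interior visits to $p$. If $c$ were trivial in $Q$, it would lift to a closed geodesic polygon with exterior angles summing to at most $\pi+k\delta$. In a CAT(0) space this sum is at least $2\pi$. So any prescribed finite set of nontrivial elements survives when $n$ is large, which gives the injectivity statement.

Lastly, the two directions of the circle $t_1$ are isolated in $\Lk(p,M)$, and no passage uses both. A path between them in $\Lk(p,\overline M)$ therefore contains at least two arcs, and has length greater than $\pi$. Thus $t_1$ is a closed geodesic of $\overline M$ with a hinge, and it represents a Morse element of $Q$.
\end{proof}

We can now assemble the main theorem.

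\begin{thm}\label{thm:main}
Let $G_1,\dots,G_m$ be torsion-free, non-cyclic groups, each containing a Morse element. Suppose that each acts geometrically on a CAT(0) space of one of the following kinds:
\begin{enumerate}
\item a cube complex;
\item a geodesically complete piecewise Euclidean complex which has dimension two, or has a point whose link has diameter greater than $\pi$;
\item a Riemannian manifold whose sectional curvatures are all negative at some point.
\end{enumerate}
Let $A$ be any torsion-free CAT(0) group. Then there are a torsion-free, non-cyclic CAT(0) group $Q$, containing $A$ and containing a Morse element, and epimorphisms $G_i\to Q$ for all $i$. These can be chosen injective on prescribed finite subsets.
\end{thm}

\begin{proof}
By Theorem \ref{thm:quot}, it suffices to show that each $G_i$ is hinged. In case (1) this is Theorem \ref{thm:cube}.

In case (2), Ballmann and Brin \cite[Section 6]{bbrin} proved that a geodesically complete piecewise Euclidean CAT(0) $2$--complex whose links all have diameter $\pi$ is a product of two trees or a Euclidean building. Such a space has no Morse geodesic line. So some link has diameter greater than $\pi$, and Lemma \ref{lem:complete} applies.

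In case (3), apply Lemma \ref{lem:manifold} to the quotient manifold. The new metric is geodesically complete, so Lemma \ref{lem:complete} applies again.
\end{proof}

\section{Applications of Theorem \ref{thm:main}}\label{sec:app}

Any property inherited by quotients can be imposed on $Q$, provided that one of the groups allowed in Theorem \ref{thm:main} has it.

\begin{cor}\label{cor:T}
Let $G$ satisfy the hypotheses on the groups $G_i$ in Theorem \ref{thm:main}, and let $A$ be a torsion-free CAT(0) group. Then $G$ has an infinite CAT(0) quotient which contains $A$, contains a Morse element, is generated by two elements, has property (T), and has no nontrivial finite quotients.
\end{cor}

\begin{proof}
Apply Theorem \ref{thm:main} to $G$ and three further groups. The first is $F_2$. The second is a torsion-free cocompact lattice in $\mathrm{Sp}(2,1)$, which is of kind (3) and has property (T). The third is $B*B$, where $B$ is a torsion-free simple cocompact lattice in a product of two trees \cite{bm}. This group is of kind (1) and has no nontrivial finite quotients.
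\end{proof}

For instance, the corollary applies to every non-cyclic right-angled Artin group which is not a direct product, and to the fundamental group of every closed negatively curved manifold. Taking $A=\Z^d$ for increasing $d$ shows that each such group has infinitely many non-isomorphic quotients of this type, since a CAT(0) group has a bound on the ranks of its free abelian subgroups.

For cubulated groups, Theorem \ref{thm:cube} adds a local condition to the coarse conditions compared in \cite{sultan}.

\begin{cor}
Let $G$ be a torsion-free, non-cyclic group acting geometrically on a CAT(0) cube complex $X$. Then the following are equivalent:
\begin{enumerate}
\item the essential core of $X$ is not a product of two unbounded complexes;
\item $G$ contains a Morse element;
\item every asymptotic cone of $G$ has cutpoints;
\item $G$ acts geometrically on a CAT(0) cube complex in which some axis has a hinge.
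\end{enumerate}
When they hold, every torsion-free CAT(0) group embeds in a CAT(0) quotient of $G$.
\end{cor}

\begin{proof}
Theorem \ref{thm:cs} gives $(1)\Rightarrow(2)$, and \cite{dms} gives $(2)\Rightarrow(3)$. Asymptotic cones of a cocompact product of unbounded complexes have no cutpoints, so $(3)\Rightarrow(1)$. Theorem \ref{thm:cube} gives $(2)\Rightarrow(4)$, and we noted $(4)\Rightarrow(2)$ in Section \ref{sec:back}. The last statement follows from Theorem \ref{thm:main}.
\end{proof}

\section{Questions}\label{sec:qu}

Our constructions of hinges use hyperplanes, a large link, or a point of negative curvature. We do not know whether the Morse property alone is enough.

\begin{qu}
Does the conclusion of Theorem \ref{thm:main} hold for all torsion-free, non-cyclic CAT(0) groups with a Morse element? Is there a version allowing torsion?
\end{qu}

Theorem \ref{thm:cube} puts a hinge on the axis of a carefully chosen element, and our relators are chosen as well. It is natural to ask about a relator given in advance.

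\begin{qu}
Let $g$ be a Morse element of a CAT(0) group $G$. Is $G/\langle\!\langle g^n\rangle\!\rangle$ a CAT(0) group for all sufficiently divisible $n$?
\end{qu}

\end{document}
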